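\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmC}{\mathrm{C}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmL}{\mathrm{L}}
\newcommand{\rmP}{\mathrm{P}}
\newcommand{\poin}{\mathfrak{p}}
\newcommand{\bub}{\mathsf{b}}
\newcommand{\ctr}{\mathbin{\llcorner}}
\newcommand{\bs}{{\scriptscriptstyle\bullet}}
\newcommand{\pt}[1]{\par\smallskip\noindent(#1)\ }
\DeclareMathOperator{\pull}{pu}
\DeclareMathOperator{\vect}{vect}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
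\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Smooth finite element systems of optimal degree\\ on arbitrary simplicial meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine for which regularities and polynomial degrees there are compatible finite element de Rham complexes of composite polynomials. The answer is the same in all dimensions and on all simplicial meshes. The complexes we construct have minimal dimension, commuting interpolators and optimal approximation order. They are piecewise polynomial on one fixed subdivision of the reference simplex, independent of the mesh. In particular, for all $n$ and $r$, there is a $\rmC^r$ element of degree $r+1$ in $\R^n$ whose degrees of freedom are the $r$-jets at vertices. We also show that the Powell--Sabin complex of Christiansen and Hu, known to be compatible in dimension 3, is compatible in any dimension exactly when its inpoints are aligned.
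\end{abstract}

\section*{Introduction}

The subject of this paper is the discretization of the de Rham complex by forms that are continuous, or several times differentiable, across the interfaces of a simplicial mesh. Such complexes give conforming methods for the Stokes equation and for equations of higher order. We ask how low the polynomial degree can be, and how few degrees of freedom (DoFs) are needed, when the simplices may be subdivided.

Christiansen and Hu \cite{CH} expressed what is required of such a complex as the \emph{compatibility} of a finite element system (FES). Their main example consists of continuous piecewise quadratic $k$-forms $u$ with continuous exterior derivative. The DoFs are the vertex values of $u$ and $\rmd u$ and the integrals on $k$-faces. They prove compatibility in dimension 3, on meshes equipped with a Worsey--Piper split, which imposes alignments between neighbouring tetrahedra. In general dimension they treat the last two spaces. They leave open the other spaces, as well as elements of high order and of higher regularity.

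Many smooth complexes have been found since. There are sequences of high order on Alfeld splits \cite{FGN}, on planar Powell--Sabin splits \cite{GLN1} and on Worsey--Farin splits of tetrahedra \cite{GLN2}. Those of \cite{FGN} are exact on a single split simplex of any dimension. In dimension 3, minimal complexes on Alfeld splits are given in \cite{BLP}, starting from quintics with second derivatives at vertices, and complexes of arbitrary smoothness and high degree are given in \cite{ChenHuang}. Stokes pairs in any dimension can be found in \cite{GN}.

Already the first space of the complex is delicate. For arbitrary $n$ and $r$, the lowest degrees we know of for $\rmC^r$ elements are the following.

-- Without subdivision, $2^nr+1$, by Hu, Lin and Wu \cite{HLW}.

-- On Alfeld splits, $2^{n-1}\lceil(3r-1)/2\rceil+1$, by Lin, Speleers and Wu \cite{LSW}.

\noindent Both use derivatives of order exponential in $n$ at vertices. The obvious lower bound on the degree is $r+1$. In the plane it is attained on the splits of Wang and Shi \cite{WS}, see also \cite{LMS}. For $r=1$ it is attained on arbitrary tetrahedral meshes \cite{SSW}, and in $\R^n$ under geometric constraints \cite{SW}.

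\medskip

Our main result is Theorem \ref{thm:main}. Prescribe the regularity $\rmC^{r_k}$ of $k$-forms, and any of the standard polynomial de Rham complexes, with closed $k$-forms of degree $q_k$. We look for a compatible FES of this regularity, which contains these polynomials and is piecewise of no higher degree. On any mesh, in any dimension, it exists if and only if $q_k>r_k$ for all $k$ and the degree drops wherever the regularity drops. It can be chosen with the smallest possible dimension, and with DoFs that use only the derivatives which the regularity requires.

The case $r_k=0$, $q_k=1$ has the degrees and DoFs of the complex in \cite{CH}, with no hypothesis on the dimension or the mesh. For scalar functions we get $\rmC^r$ elements of degree $r+1$ for all $n$ and $r$. The price is a subdivision which comes out of the proof, and which we expect to have very many pieces. We therefore also return to the simple split used in \cite{CH}. Theorem \ref{thm:ps} extends their compatibility theorem, for the same spaces, to all dimensions, and shows that the alignment condition they suggest is necessary and sufficient.

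Three known ideas are used. Integration along a transversal direction raises both degree and smoothness by one, as in the theory of box splines \cite{BHR}. Functions are extended by the reflections of Hestenes \cite{Hes}. Polynomial spaces are completed to a minimal FES, as Christiansen and Gillette did for restrictions that are pullbacks \cite{CG}. The new ingredient is an extension theorem for jets of closed forms which does not raise the degree.

We proceed as follows. Notation is fixed in \S\ref{sec:types}. In \S\ref{sec:tools} we lift data from a face of a simplex, and in \S\ref{sec:closed} we deduce a Poincar\'e lemma and the extension theorem. The finite element spaces are constructed in \S\ref{sec:spaces}. The Powell--Sabin complex is treated in \S\ref{sec:ps}.

\section{Restrictions and types of complexes}\label{sec:types}

Let $\calT$ be a finite simplicial mesh of a domain $\Omega\subset\R^n$, $n\ge2$. It contains oriented simplices of all dimensions, and the letter $S$ is reserved for $n$-simplices. For a simplex $T$, we write $\partial T$ for the complex of its proper faces, $(\calC^\bs(T),\delta)$ for its simplicial cochains, $\vect T$ for its tangent space and $\pull_T$ for the pullback to $T$. Contraction with a vector $e$ is written $u\ctr e$. The Koszul and Poincar\'e operators centred at $W$ act on $k$-forms by
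\[
(\kappa u)(x)=u(x)\ctr(x-W),\qquad
(\poin u)(x)=\int_0^1t^{k-1}u(W+t(x-W))\ctr(x-W)\,\rmd t .
\]
For $k\geq1$ one has $\rmd\poin u+\poin\rmd u=u$. If $u$ is homogeneous of degree $j$ about $W$, then $\poin u=\kappa u/(k+j)$.

\paragraph{Splines.}
A \emph{spline} on a convex polyhedron $X$ is a function which is polynomial on each chamber of some finite family of hyperplanes. The family is not fixed. We denote by $\calS^r_p(X)$ the space of splines of degree at most $p$ and class $\rmC^r$. No continuity is imposed when $r=-1$.

Let $\calS^r_p\Lambda^k$ be the space of $k$-forms with coefficients in $\calS^r_p(\R^n)$. When $r=-1$ we require that the pullbacks to interfaces be single-valued. In all cases $\rmd u$ can be computed piecewise, pullbacks to simplices are well defined and commute with $\rmd$, and Stokes' theorem holds.

\begin{definition}
A form $u$ is \emph{$r$-flat} on $T$ if $\pull_Tu=0$ and all partial derivatives of $u$ of order at most $r$ vanish on $T$. For $r<0$ only the first condition remains. We write $u\equiv_r u'$ on $T$ if $u-u'$ is $r$-flat on $T$. An element $u$ of $\calS^r_p\Lambda^k$ is \emph{closed along} $T$ if $\rmd u$ is $(r-1)$-flat on $T$.
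\end{definition}

\paragraph{Regularities and degrees.}
A \emph{type} consists of integers $r_k\ge-1$ and $q_k\ge0$, for $1\le k\le n$, such that
\[
r_{k+1}\ge r_k-1,\qquad q_{k+1}\in\{q_k,\,q_k-1\}\qquad(1\le k<n).
\]
The first condition is no loss, since $\rmd$ maps $\rmC^r$ to $\rmC^{r-1}$. We put $r_0=0$, $q_0=q_1+1$, $q_{n+1}=q_n-1$ and $p_k=q_{k+1}+1$. The second condition describes the polynomial de Rham complexes of \cite{AFW}:
\[
P^k=\begin{cases}\rmP_{p_k}\Lambda^k&\text{if }p_k=q_k,\\
\rmP^-_{p_k}\Lambda^k=\rmP_{q_k}\Lambda^k+\kappa\rmP_{q_k}\Lambda^{k+1}&\text{if }p_k=q_k+1.\end{cases}
\]
These spaces are affine invariant. The space $P^k$ contains $\rmP_{q_k}\Lambda^k$, and its closed elements have degree at most $q_k$.

A piecewise smooth $k$-form $u$, with single-valued pullbacks, has \emph{regularity} $(r_k)$ if $u$ is $\rmC^{r_k}$ and $\rmd u$ is $\rmC^{r_{k+1}}$. Its \emph{restriction} $\rho_Tu$ consists of $\pull_Tu$, the derivatives of $u$ of order at most $r_k$ on $T$, and those of $\rmd u$ of order at most $r_{k+1}$ on $T$. We put $\rmd\rho_Tu=\rho_T\rmd u$. When all $r_k=0$ this is the double trace of \cite{CH}, and when $r_k=r_{k+1}=-1$ it is the pullback.

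\paragraph{Finite element systems.}
A FES of regularity $(r_k)$ consists of finite-dimensional complexes $A^\bs(S)$ of forms of this regularity, containing the constant functions, such that $A^k(T)=\rho_TA^k(S)$ does not depend on $S\supseteq T$. It has \emph{type} $(r_k,q_k)$ if $A^k(S)$ contains $P^k$ and consists of splines of degree at most $p_k$.

For a subcomplex $\calT'$ of $\calT$, the space $A^k(\calT')$ consists of the families $(u_T)_{T\in\calT'}$, $u_T\in A^k(T)$, that are consistent under restriction. Thus $A^k(\calT)$ is a space of forms of regularity $(r_k)$ on $\Omega$. The kernel of $A^k(T)\to A^k(\partial T)$ is denoted $A^k_0(T)$. The FES is \emph{compatible} if all these maps are onto and all sequences $0\to\R\to A^0(T)\to A^1(T)\to\cdots$ are exact. We use the following facts about a compatible FES, from \cite[\S4]{CH}.
\begin{itemize}
\item[(F1)] Restriction to any subcomplex is onto, and $\dim A^k(\calT)=\sum_{T\in\calT}\dim A^k_0(T)$.
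\item[(F2)] Integration induces an isomorphism from the cohomology of $A^\bs(\calT')$ to the simplicial cohomology of $\calT'$.
\item[(F3)] The complex $A^\bs_0(T)$ has cohomology only at index $\dim T$, where integration identifies it with $\R$.
\end{itemize}

\section{Tools for splines of low degree}\label{sec:tools}

In this section and the next the ambient dimension may be any $n\ge1$.

\paragraph{Integration along a direction.}

\begin{lemma}\label{lem:int}
Let $X\subseteq\R^N$ be a convex polyhedron with nonempty interior and let $g\in\calS^r_p(X)$, $r\ge-1$. Let $e$ be a vector parallel to none of the hyperplanes used for $g$. Suppose that $X-te\subseteq X$ for $t\ge0$, and that $g(x-te)=0$ for $t\ge C(1+|x|)$. Then
\[
G(x)=\int_0^\infty g(x-te)\,\rmd t
\]
belongs to $\calS^{r+1}_{p+1}(X)$, and $\partial_eG=g$.

Moreover every $g\in\calS^r_p(\R^N)$ equals $\partial_eG$ for some $e$ and some $G\in\calS^{r+1}_{p+1}(\R^N)$.
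\end{lemma}

\begin{proof}
\pt{i} The line $t\mapsto x-te$ meets each hyperplane at a time which is affine in $x$. The order of these times and of $0$ is constant on the chambers of a finite family of hyperplanes. On such a chamber, $G$ is a sum of integrals of fixed polynomials between affine limits. So $G$ is a spline of degree at most $p+1$. Clearly $\partial_eG=g$.

\pt{ii} Each line meets the hyperplanes in finitely many points. By dominated convergence $G$ is continuous, even if $g$ is not. The distributional derivatives of $g$ of order at most $r+1$ are splines satisfying the same hypotheses, and differentiation commutes with the integral. Hence $G$ is $\rmC^{r+1}$.

\pt{iii} For the last claim, choose $e$ parallel to none of the hyperplanes. For $t\ge C(1+|x|)$ the point $x-te$ lies in one fixed chamber. Subtract from $g$ its polynomial on that chamber, which has a polynomial antiderivative, and apply the first claim.
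\end{proof}

\paragraph{Lifting from a face.}
Let $S=[V_0,\dots,V_n]$ have barycentric coordinates $\lambda_0,\dots,\lambda_n$, and let $F=[V_0,\dots,V_m]$. As coordinates on $\R^n$ we use $y=(\lambda_1,\dots,\lambda_m)$ and $z=(\lambda_{m+1},\dots,\lambda_n)$, so that $z=0$ on $F$.

\begin{lemma}\label{lem:lift}
Let $\alpha$ be a multi-index with $j=|\alpha|\le r<p$, and let $g\in\calS^{r-j}_{p-j}(F)$. There is $f\in\calS^r_p(\R^n)$ such that
\[
f(y,z)=z^\alpha g(y)+O(|z|^{j+1})\qquad\text{for }(y,0)\in F .
\]
If $m<n$ and $g$ is $(r-j)$-flat on $\partial F$, then $f$ can be chosen $r$-flat on every face of $S$ that does not contain $F$.
\end{lemma}

\begin{proof}
\pt{i} Put $s=r-j$. Regard $g$ as a function of $\mu=(\lambda_0,\dots,\lambda_m)$, and extend it to a function $G$ on the orthant $[0,\infty)^{m+1}$, homogeneous of degree $p-j$. This is a spline of degree at most $p-j$. It is $\rmC^s$ away from the origin, and also at the origin because $p-j>s$.

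If $g$ is $s$-flat on $\partial F$, extend $G$ by zero to $\R^{m+1}$. Otherwise extend it across one coordinate hyperplane at a time, by the formula
\[
G(\dots,\mu_l,\dots)=\sum_{b=1}^{s+1}c_b\,G(\dots,-b\mu_l,\dots)\qquad(\mu_l<0),
\]
where $\sum_bc_b(-b)^i=1$ for $0\le i\le s$. In both cases $G\in\calS^s_{p-j}(\R^{m+1})$.

\pt{ii} By Lemma \ref{lem:int}, $G=\partial_{e_1}\cdots\partial_{e_j}\tilde G$ for some vectors $e_l$ and some $\tilde G\in\calS^r_p(\R^{m+1})$. Write $z^\alpha=\lambda_{i_1}\cdots\lambda_{i_j}$ and $\zeta=\lambda_{m+1}+\dots+\lambda_n$. Choose $M>\sum_l|e_l|$, put $\mathbf 1=(1,\dots,1)$, and define
\begin{equation}\label{eq:lift}
f=\int_0^{\lambda_{i_1}}\!\!\cdots\int_0^{\lambda_{i_j}}
G\Big(\mu-M\zeta\mathbf 1+\sum_{l=1}^jt_le_l\Big)\,\rmd t_j\cdots\rmd t_1 .
\end{equation}
Carrying out the integrations expresses $f$ as a signed sum of $2^j$ compositions of $\tilde G$ with affine maps. Hence $f\in\calS^r_p(\R^n)$. As $G$ is locally Lipschitz, the integrand is $g(y)+O(|z|)$. This gives the expansion.

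\pt{iii} Suppose that $m<n$ and that $G$ was extended by zero. A face not containing $F$ lies in a facet $\{\lambda_l=0\}$ of $S$ with $l\le m$. At a point of this facet where $\zeta>0$, we have $0\le\lambda_i\le\zeta$ for $i>m$. So the $l$-th coordinate of the argument of $G$ in \eqref{eq:lift} is negative, uniformly in $t$, and $f$ vanishes near the point. Such points are dense in the facet, so $f$ is $r$-flat on it.
\end{proof}

\begin{corollary}\label{cor:loc}
Let $0\le r<p$ and $m<n$. Suppose $u\in\calS^r_p\Lambda^k$ is $r$-flat on $\partial F$. Then there is $\tilde u\in\calS^r_p\Lambda^k$ with $\tilde u\equiv_ru$ on $F$, which is $r$-flat on every face of $S$ not containing $F$.
\end{corollary}

\begin{proof}
We work with each coefficient, start from $\tilde u=0$, and let $j$ run from $0$ to $r$. At each stage $u-\tilde u$ is $r$-flat on $\partial F$. For $|\alpha|=j$, the function $\partial_z^\alpha(u-\tilde u)/\alpha!$ on $F$ is therefore in $\calS^{r-j}_{p-j}(F)$ and is $(r-j)$-flat on $\partial F$. Add its lift to $\tilde u$. After this stage, $\partial_z^\alpha(u-\tilde u)=0$ on $F$ for all $|\alpha|\le j$.
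\end{proof}

\section{Potentials and extensions of closed forms}\label{sec:closed}

\paragraph{A Poincar\'e lemma along a simplex.}
The operator $\poin$ does not improve regularity, and preserves splines only on conical subdivisions. We use Lemma \ref{lem:int} in its place.

\begin{proposition}\label{prop:poin}
Let $p>r\ge-1$ and $k\ge1$. If $u\in\calS^r_p\Lambda^k$ is closed along a simplex $T$, there is $v\in\calS^{r+1}_{p+1}\Lambda^{k-1}$ with $\rmd v\equiv_ru$ on $T$.
\end{proposition}

\begin{proof}
We use induction on $m=\dim T$, for all ambient dimensions at once. Regard $T$ as a face of an $n$-simplex, with coordinates $(y,z)$ as above.

\pt{i} We first reduce to the case $\pull_Tu=0$. This is automatic if $k>m$, so let $1\le k\le m$. Work in the affine hull $L$ of $T$, and let $u'$ be the pullback of $u$ to $L$. It is closed on $T$, hence closed along the facet $F=\{\lambda_0=0\}$ of $T$. The induction hypothesis, applied in $L$, gives $v_1$ such that $u''=u'-\rmd v_1$ is $r$-flat on $F$.

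Extend $u''|_T$ by zero to the cone $X=\{\lambda_1,\dots,\lambda_m\ge0\}\subset L$. The extension is closed in the sense of distributions and has coefficients in $\calS^r_p(X)$. Choose $e$, parallel to none of its hyperplanes, with $\rmd\lambda_i(e)<0$ for $1\le i\le m$. Then $X-te\subseteq X$ for $t\geq0$, and $\rmd\lambda_0(e)>0$. By Lemma \ref{lem:int},
\[
v_2(x)=\int_0^\infty u''(x-te)\ctr e\;\rmd t
\]
has coefficients in $\calS^{r+1}_{p+1}(X)$. Cartan's formula gives $\rmd(u''\ctr e)=\partial_eu''$, so $\rmd v_2=u''$. Extend the coefficients of $v_1+v_2$ from $T$ to $\R^n$, by Lemma \ref{lem:lift} with $\alpha=0$, and subtract the differential of the resulting form from $u$. Now $\pull_Tu=0$. If $r=-1$ or $m=n$ we are done.

\pt{ii} Suppose that $0\le j\le r$ and that the Taylor expansion of $u$ in $z$, at points of $T$, has no terms of order less than $j$. Let $u_j$ be the term of order $j$. It is homogeneous in $z$, with coefficients in $\calS^{r-j}_{p-j}(T)$. Split $\rmd=\rmd_y+\rmd_z$. Then $\rmd_zu_j=0$. This is trivial for $j=0$, and for $j\ge1$ it is the term of order $j-1$ of $\rmd u$, which is $(r-1)$-flat on $T$.

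Let $u_{j,l}$ be the part of $u_j$ containing $l$ factors $\rmd z_i$. We have $u_{0,0}=\pull_Tu=0$. With the Koszul operator $\kappa_z$ in the variables $z$, the form
\[
w=\sum_{l\,:\,j+l>0}\frac{\kappa_zu_{j,l}}{j+l}
\]
therefore satisfies $\rmd_zw=u_j$. It is homogeneous of degree $j+1$ in $z$, with coefficients in $\calS^{r-j}_{p-j}(T)$. Lemma \ref{lem:lift}, with parameters $(r+1,p+1)$, gives $v\in\calS^{r+1}_{p+1}\Lambda^{k-1}$ whose expansion begins with $w$. The expansion of $\rmd v$ begins with $\rmd_zw=u_j$. So $u-\rmd v$ is closed along $T$ and has no terms of order at most $j$. Applying this for $j=0,\dots,r$ completes the proof.
\end{proof}

\paragraph{Extension from the boundary.}
The only obstruction to extending closed jets is the one given by Stokes' theorem.

\begin{proposition}\label{prop:ext}
Let $p>r\ge-1$, with $r\ge0$ if $k=0$, and let $T$ be a simplex. For each $F\in\partial T$ let $u_F\in\calS^r_p\Lambda^k$ be closed along $F$, with $u_F\equiv_ru_{F'}$ on $F'$ whenever $F'\subset F$. Let $c\in\calC^k(T)$ satisfy $\delta c=0$, and $c_F=\int_Fu_F$ for the $k$-faces $F\in\partial T$.

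Then there is a closed form $u\in\calS^r_p\Lambda^k$ with $u\equiv_ru_F$ on each $F\in\partial T$, whose integrals on the $k$-faces of $T$, including $T$ itself if $\dim T=k$, are given by $c$.
\end{proposition}

\begin{proof}
We use induction on $k$, for all $p$, $r$ and $T$ at once.

\pt{i} For $k=0$ the cochain $c$ is a constant, and $u_F\equiv_rc$ on $F$. Take $u=c$.

\pt{ii} For $k\ge1$ choose $c'\in\calC^{k-1}(T)$ with $\delta c'=c$. We construct $v\in\calS^{r+1}_{p+1}\Lambda^{k-1}$ such that, for every $F\in\partial T$,
\begin{equation}\label{eq:inv}
\rmd v\equiv_ru_F\text{ on }F,\qquad\text{and}\qquad\int_Fv=c'_F\ \text{ if }\dim F=k-1 .
\end{equation}
Then $u=\rmd v$ is as required. If $\dim T=k$, its integral on $T$ is $c_T$ by Stokes' theorem.

\pt{iii} Start from $v=0$ and go through the faces in order of nondecreasing dimension. Suppose that \eqref{eq:inv} holds on the faces preceding $F$. Proposition \ref{prop:poin} gives $v_F\in\calS^{r+1}_{p+1}\Lambda^{k-1}$ with $\rmd v_F\equiv_ru_F$ on $F$. The form $v-v_F$ is closed along each proper face of $F$. The cochain $c'-\int v_F$ on $F$ is a cocycle, since $\delta c'=c$, and on $\partial F$ it agrees with the integrals of $v-v_F$.

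Apply the induction hypothesis on $F$, with parameters $(k-1,r+1,p+1)$, and add the resulting closed form to $v_F$. Then $v_F$ satisfies \eqref{eq:inv} on $F$, and $v_F-v$ is $(r+1)$-flat on $\partial F$. Take an $n$-simplex having $T$ as a face. Corollary \ref{cor:loc} gives a form which agrees with $v_F-v$ to order $r+1$ on $F$ and is $(r+1)$-flat on the preceding faces. Adding it to $v$ establishes \eqref{eq:inv} on $F$ and preserves it on these faces.
\end{proof}

\section{Finite element spaces on arbitrary meshes}\label{sec:spaces}

\paragraph{Necessary conditions.}

\begin{proposition}\label{prop:nec}
If some mesh carries a compatible FES of type $(r_k,q_k)$, then
\begin{equation}\label{eq:adm}
q_k>r_k\ \text{ for all }k,\qquad\text{and}\qquad q_{k+1}<q_k\ \text{ whenever }r_{k+1}<r_k .
\end{equation}
\end{proposition}

\begin{proof}
At index $0$ both conditions hold by our conventions. Let $k\ge1$, and note that the elements of $\rmd A^{k-1}(S)$ have degree at most $q_k$.

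\pt{i} Suppose $q_k\le r_k$. Let $\theta\neq0$ be a constant $k$-form and $V$ a vertex of $S$. By exactness at $V$ and (F1), there is $v\in A^{k-1}(S)$ with $\rho_V\rmd v=\rho_V\theta$ and with zero restrictions at the other vertices. The spline $\rmd v$ is $\rmC^{r_k}$ and has degree at most $r_k$, so it is a polynomial. It is $r_k$-flat at a vertex, hence zero. This contradicts $\rmd v(V)=\theta$.

\pt{ii} Suppose $r_k=r$, $r_{k+1}=r-1$ and $q_k=q_{k+1}=q>r$, with $k<n$. Choose coordinates $(y,z,x_1,\dots,x_{n-2})$ in which an edge $E$ of $S$ lies on the $y$-axis. Put $\xi=\rmd x_1\wedge\dots\wedge\rmd x_{k-1}$ and
\[
w=z^ry^{q-r}\,\rmd z\wedge\rmd y\wedge\xi,\qquad u=\kappa w\in P^k .
\]
Then $\rmd u=(q+k+1)w$ is $(r-1)$-flat on $E$. By exactness on $E$, we have $\rho_Eu=\rho_E\rmd v$ for some $v\in A^{k-1}(S)$. The coefficient of $\rmd z\wedge\xi$ in $\partial_z^ru$ is $-r!\,y^{q-r+1}$. But $\partial_z^r\rmd v$ has degree at most $q-r$, a contradiction.
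\end{proof}

From now on we assume \eqref{eq:adm}.

\paragraph{Prescribing boundary data and differential.}
Let $\calA^k$ be the space of forms in $\calS^{r_k}_{p_k}\Lambda^k$ whose differential is $\rmC^{r_{k+1}}$. For a simplex $T$, put $\calA^k(T)=\rho_T\calA^k$. It has the subspaces
\[
P^k(T)=\rho_TP^k,\qquad
\calZ^k(T)=\rho_T\{u\in\calS^{r_k}_{q_k}\Lambda^k:\rmd u=0\}.
\]
Let $B^k(T)$ be the space of pairs $b=(a,c)\in\calA^k(\partial T)\times\calC^k(T)$ such that $c$ gives the integrals of $a$ on the $k$-faces in $\partial T$. The cochain carries extra information only when $k=\dim T$. With $\rmd(a,c)=(\rmd a,\delta c)$ these spaces form a complex, and restriction and integration define a cochain map $R:\calA^\bs(T)\to B^\bs(T)$. Put
\[
D^k(T)=\{(b,w)\in B^k(T)\times\calZ^{k+1}(T):\rmd b=Rw\},
\]
and define $\Theta:\calA^k(T)\to D^k(T)$ by $\Theta u=(Ru,\rmd u)$.

\begin{lemma}\label{lem:data}
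\begin{itemize}
\item[(a)] The map $\Theta$ is onto.
\item[(b)] If $b=(a,c)$ is closed and $a_F\in\calZ^k(F)$ for all $F\in\partial T$, then $(b,0)\in\Theta\calZ^k(T)$.
\item[(c)] The closed elements of $P^k(T)$ belong to $\calZ^k(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
\pt{i} Claim (b) is Proposition \ref{prop:ext} with $(r,p)=(r_k,q_k)$.

\pt{ii} Let $(b,w)\in D^k(T)$. By Proposition \ref{prop:poin}, $w=\rho_T\rmd v$ with $v\in\calS^{r_{k+1}+1}_{p_k}\Lambda^k\subseteq\calA^k$. For $k=n$ take $v=0$. Subtracting $\Theta\rho_Tv$, we may suppose $w=0$, so $\rmd b=0$. Since $r_{k+1}\ge r_k-1$, the components of $b$ are represented by forms in $\calS^{r_k}_{p_k}\Lambda^k$ that are closed along their faces. Proposition \ref{prop:ext} with $(r,p)=(r_k,p_k)$ gives (a).

\pt{iii} Let $u\in P^k$, with $\rmd u$ being $r_{k+1}$-flat on $T$. If $k=0$, then $u$ has the restriction of a constant. If $k\ge1$ and $p_k=q_k$, apply Proposition \ref{prop:poin} with $(r,p)=(r_k,q_k)$. Otherwise $q_{k+1}=q_k$, and $r_{k+1}\ge r_k$ by \eqref{eq:adm}. Centre $\poin$ at a point of $T$. As $T$ is convex, $\poin\rmd u$ is $r_{k+1}$-flat on $T$, so $\rho_T\poin\rmd u=0$. The form $u-\poin\rmd u$ is a closed element of $P^k$, so it has degree at most $q_k$. This gives (c).
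\end{proof}

By (c), $\Theta P^k(T)\cap\Theta\calZ^k(T)=\Theta\big(P^k(T)\cap\calZ^k(T)\big)$. Extend a basis of this intersection to bases of the two subspaces, and extend their union to a basis of $D^k(T)$. Choosing preimages, we get a linear right inverse $H_T$ of $\Theta$ such that
\begin{equation}\label{eq:H}
H_T\Theta P^k(T)\subseteq P^k(T),\qquad H_T\Theta\calZ^k(T)\subseteq\calZ^k(T).
\end{equation}

We make this choice only on one reference $m$-simplex $\hat T_m\subset\R^n$ for each $m$. For an $m$-simplex $T\in\calT$, let $h_T$ be its diameter. For a vertex, use the diameter of an adjacent $n$-simplex. Choose an affine automorphism $\Phi_T$ of $\R^n$ that maps $\hat T_m$ onto $T$, and maps vectors normal to $\hat T_m$ to vectors normal to $T$ by $h_T$ times an isometry. All the spaces above are affine invariant, and we define $H_T$ by transport through $\Phi_T$.

\paragraph{Definition of the spaces.}
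The closed polynomial bubbles on $T$ are
\[
N^k(T)=\{u\in P^k(T):\Theta u=0\}\subseteq\calZ^k(T).
\]
We define $A^k(T)\subset\calA^k(T)$ by increasing induction on $\dim T$ and, for each $T$, by decreasing induction on $k$, starting from $A^{n+1}(T)=0$. Let $B^k_A(T)$ consist of the $(a,c)\in B^k(T)$ with $a\in A^k(\partial T)$. Put
\begin{align}
D^k_A(T)&=\{(b,w)\in D^k(T):b\in B^k_A(T),\ w\in A^{k+1}(T)\},\nonumber\\
A^k(T)&=H_TD^k_A(T)\oplus N^k(T).\label{eq:A}
\end{align}
These spaces are finite-dimensional, and are stable under $\rmd$ and under restriction. The map $\Theta:A^k(T)\to D^k_A(T)$ is onto, with kernel $N^k(T)$.

\begin{proposition}\label{prop:comp}
The spaces \eqref{eq:A} form a compatible FES of type $(r_k,q_k)$. The closed elements of $A^k(T)$ belong to $\calZ^k(T)$.
\end{proposition}

\begin{proof}
Suppose that everything has been proved on $\partial T$.

\pt{i} A closed element of $A^k(T)$ has the form $H_T(b,0)+\nu$ with $\nu\in N^k(T)$. The components of $b$ are closed, so they lie in the spaces $\calZ^k(F)$. By Lemma \ref{lem:data}(b) and \eqref{eq:H}, the element lies in $\calZ^k(T)$.

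\pt{ii} We show $P^k(T)\subseteq A^k(T)$ by decreasing induction on $k$. If $u\in P^k(T)$, then $\Theta u\in D^k_A(T)$. By \eqref{eq:H}, $u-H_T\Theta u\in N^k(T)$, so $u\in A^k(T)$.

\pt{iii} Let $b\in B^k_A(T)$. Then $w=H_T(\rmd b,0)$ is a closed element of $A^{k+1}(T)$ with $Rw=\rmd b$. By (i), $(b,w)\in D^k_A(T)$. So $H_T(b,w)$ is an element of $A^k(T)$ that extends $b$. Thus $A^k(T)\to A^k(\partial T)$ is onto. In particular $A^k(F)=\rho_FA^k(T)$ for $F\in\partial T$, by (F1) on $\partial T$.

\pt{iv} The surjections $B^\bs_A(T)\to A^\bs(\partial T)$ and $\calC^\bs(T)\to\calC^\bs(\partial T)$ have the same kernel, namely $\R$ at index $\dim T$. By (F2) on $\partial T$ and the five lemma, $B^\bs_A(T)$ has the cohomology of $\calC^\bs(T)$. So it is exact at positive indices. If $w\in A^{k+1}(T)$ is closed, we can therefore write $Rw=\rmd b$ with $b\in B^k_A(T)$. Then $H_T(b,w)\in A^k(T)$ has differential $w$. Finally, the closed elements of $A^0(T)$ are the constants.
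\end{proof}

\paragraph{Degrees of freedom and minimality.}
For $k$-forms, let $\langle u,\nu\rangle_T$ be the $\rmL^2(\hat T_m)$ product of the $r_k$-jets of $\Phi_T^\star u$ and $\Phi_T^\star\nu$. If $r_k=-1$, use their pullbacks to $\hat T_m$. This product is positive definite on $N^k(T)$. We attach to $T$ the DoFs
\begin{equation}\label{eq:dof}
\int_Tu\ \ (\text{if }k=\dim T),\qquad
\langle u,\nu\rangle_T\ \ (\nu\in N^k(T)),\qquad
\langle\rmd u,\nu\rangle_T\ \ (\nu\in N^{k+1}(T)).
\end{equation}
Here $\nu$ runs through bases transported from $\hat T_m$. These are projection-based DoFs in the sense of \cite{DB}, but all the test functions are polynomials. They depend only on $\rho_Tu$.

\begin{proposition}\label{prop:dof}
The DoFs \eqref{eq:dof} are unisolvent, and the associated interpolator $I$ commutes with $\rmd$. Any compatible FES $\tilde A$ of regularity $(r_k)$, with $P^k\subseteq\tilde A^k(S)$ for all $k$ and $S$, satisfies $\dim\tilde A^k(\calT)\ge\dim A^k(\calT)$ for all $k$.
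\end{proposition}

\begin{proof}
\pt{i} Let $\epsilon$ be $1$ if $k=\dim T$ and $0$ otherwise. The image $\Theta A^k_0(T)$ consists of the pairs $((0,c),w)$, where $c$ is supported on $T$ and $w\in N^{k+1}(T)$. Hence
\begin{equation}\label{eq:dim}
\dim A^k_0(T)=\epsilon+\dim N^k(T)+\dim N^{k+1}(T),
\end{equation}
which is the number of DoFs attached to $T$. If they vanish on $u\in A^k_0(T)$, we get first $\rmd u=0$, then $u\in N^k(T)$, then $u=0$. Together with (F1) this proves unisolvence.

\pt{ii} By Stokes' theorem and $\rmd\rmd=0$, the DoFs of $\rmd u$ are linear combinations of those of $u$. So $\rmd Iu$ and $I\rmd u$ have the same DoFs.

\pt{iii} Let $Y^k$ be $\tilde A^k_0(T)$ if $k\ne\dim T$, and its subspace with zero integral otherwise. By (F3), $Y^k$ has codimension $\epsilon$ and $Y^\bs$ is exact. The closed elements of $Y^k$ include $N^k(T)$. So $\dim Y^k\ge\dim N^k(T)+\dim N^{k+1}(T)$. We conclude by \eqref{eq:dim} and (F1).
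\end{proof}

\paragraph{A universal subdivision.}
We call $\calT$ \emph{shape regular} with constant $C_0$ if $C_0$ bounds the ratio of diameter to inradius of each $n$-simplex, and the ratio of the diameters of any two intersecting $n$-simplices.

\begin{proposition}\label{prop:univ}
There is a simplicial subdivision $\calR$ of $\hat T_n$, invariant under permutations of the vertices and depending only on $n$ and the type, such that for every mesh the elements of $A^k(S)$ are piecewise polynomial on $\Phi_S\calR$. On shape regular meshes,
\begin{equation}\label{eq:stab}
\|\Phi_S^\star u\|\le C\max\{|\ell(u)|:\ell\text{ a DoF attached to a face of }S\},\qquad u\in A^k(S).
\end{equation}
Here $\|\cdot\|$ is any fixed piecewise Sobolev norm on $\calR$, and $C$ depends only on that norm, $n$, the type and $C_0$.
\end{proposition}

\begin{proof}
\pt{i} We claim that there are finite-dimensional spaces $U^k_m\subset\calA^k(\hat T_m)$ which contain $\Phi_T^\star A^k(T)$ for every $m$-simplex $T$ of every mesh. We follow the induction in \eqref{eq:A}.

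Let $F$ be an $l$-face of $T$, $l<m$. The map $\Phi_F^{-1}\Phi_T$ sends a face $\hat F$ of $\hat T_m$ onto $\hat T_l$, and on $\hat F$ it is one of finitely many affine bijections. Let $u\in A^k(T)$. By the chain rule, each component of $\rho_{\hat F}\Phi_T^\star u$ is a linear combination, with constant coefficients, of components of an element of $U^k_l$ composed with this bijection. Only the coefficients depend on the geometry. So $\Phi_T^\star D^k_A(T)$ lies in a fixed finite-dimensional subspace of $D^k(\hat T_m)$. Let $U^k_m$ be the sum of its image under $H_{\hat T_m}$ and of $N^k(\hat T_m)$.

\pt{ii} One finite family of hyperplanes serves for all elements of the spaces $U^k_n$. Add its images under the permutations of the vertices. Let $\calR$ be the barycentric subdivision of the resulting cell decomposition of $\hat T_n$. By symmetry, the subdivisions $\Phi_S\calR$ match on common faces.

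\pt{iii} For $u\in A^k(T)$ we have $u=H_T(Ru,\rmd u)+\nu$, where $\nu\in N^k(T)$ is determined by the products of $u-H_T(Ru,\rmd u)$ with $N^k(T)$. On $\hat T_m$ these are fixed linear operations between fixed finite-dimensional spaces. By shape regularity, the differentials of the maps $\Phi_F^{-1}\Phi_T$ and of their inverses are bounded. The same induction now gives \eqref{eq:stab}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\calT$ be any simplicial mesh in any dimension $n\ge2$. There is a compatible FES of type $(r_k,q_k)$ on $\calT$ if and only if \eqref{eq:adm} holds. In that case it can be chosen with the following properties.
\begin{itemize}
\item It is piecewise polynomial on a subdivision of each simplex which is the affine image of a fixed one, depending only on $n$ and the type.
\item At every index, it has minimal dimension among the compatible FES of regularity $(r_k)$ that contain $P^\bs$.
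\item The DoFs \eqref{eq:dof} are unisolvent, and their interpolator $I$ commutes with $\rmd$.
\item On shape regular meshes, for $k$-forms $u$ of class $\rmC^{q_k+1}$ and $0\le j\le q_k+1$,
\[
|u-Iu|_{\mathrm W^{j,\infty}(S)}\le Ch_S^{q_k+1-j}|u|_{\mathrm W^{q_k+1,\infty}(S)} .
\]
Derivatives are taken piecewise, and $C$ depends only on $n$, the type and $C_0$.
\end{itemize}
\end{theorem}

\begin{proof}
By Propositions \ref{prop:nec}, \ref{prop:comp}, \ref{prop:dof} and \ref{prop:univ}, only the estimate remains. The DoFs involve derivatives of $u$ of order at most $\max(r_k,r_{k+1}+1,1)\le q_k+1$, and $I$ reproduces $\rmP_{q_k}\Lambda^k$. Subtract a Taylor polynomial of degree $q_k$, apply \eqref{eq:stab}, and scale.
\end{proof}

\paragraph{Elements of lowest order.}

\begin{corollary}\label{cor:low}
Suppose that $r_{k+1}\in\{r_k,r_k-1\}$ for $1\le k<n$, and take $q_k=r_k+1$ for $1\le k\le n$. Then the restrictions at vertices, and for $k\ge1$ the integrals on $k$-faces, are unisolvent DoFs for $A^k$.

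In particular, for all $n\geq2$ and $r\ge0$, every simplicial mesh in $\R^n$ carries a $\rmC^r$ finite element of piecewise degree $r+1$, which contains $\rmP_{r+1}$ and whose DoFs are the derivatives of order at most $r$ at the vertices.
\end{corollary}

\begin{proof}
\pt{i} At a vertex $V$, the space $P^k(V)$ contains all possible restrictions. Indeed, given $u$, let $w$ be the Taylor polynomial of $\rmd u$ of order $r_{k+1}$, which is closed. Let $w'$ be that of $u-\poin w$ of order $r_k$, which is also closed. Then $\poin w+w'\in P^k$ has the same restriction as $u$.

\pt{ii} It remains to show that $N^k(T)=0$ when $\dim T\ge1$. This is clear for $k=0$. For $k\ge1$, the proof of Lemma \ref{lem:data}(c) shows that an element of $N^k(T)$ is represented by a polynomial $u$ of degree at most $r_k+1$.

If $r_k=-1$, then $u$ is constant and has zero integrals on the $k$-faces of $T$, so $\pull_Tu=0$. If $r_k\ge0$, the derivatives of order $r_k$ are affine and vanish at the vertices, hence on $T$. The derivatives of order $r_k-1$ are then constant on $T$, hence zero, and so on. In both cases $\rho_Tu=0$.

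\pt{iii} For the last claim, take $A^0$ for the type $r_k=r-1$, $q_k=r$.
\end{proof}

\paragraph{Stokes pairs.}
When $r_{n-1}\ge0$, the last two spaces form an $\rmH^1$-conforming Stokes pair with exactly divergence-free velocities. It is stable.

\begin{corollary}
Let $\Omega$ be connected and Lipschitz, $\calT$ shape regular, and $r_{n-1}\ge0$. For each $f\in A^n(\calT)$ there is $v\in A^{n-1}(\calT)$ with $\rmd v=f$ and $\|v\|_{\rmH^1}\le C\|f\|_{\rmL^2}$, where $C$ depends only on $\Omega$, the type and $C_0$.

Suppose that $f$ has zero integral and zero restrictions to the simplices in $\partial\Omega$, the latter being automatic if $r_n=-1$. Then $v$ can be chosen to vanish on $\partial\Omega$.
\end{corollary}

\begin{proof}
Choose $w\in\rmH^1$, in the second case $w\in\rmH^1_0$, with $\rmd w=f$ and $\|w\|_{\rmH^1}\le C\|f\|_{\rmL^2}$, see \cite[Chapter I, \S2]{GR}. Let $w_T$ be the mean of $w$ on some $n$-simplex containing $T$. In the second case put $w_T=0$ for $T\subset\partial\Omega$. Define $v$ by the DoFs
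\[
\int_Tv=\int_Tw,\qquad\langle v,\nu\rangle_T=\langle w_T,\nu\rangle_T,\qquad\langle\rmd v,\nu\rangle_T=\langle f,\nu\rangle_T .
\]
Then $\rmd v$ has the DoFs of $f$, so $\rmd v=f$. In the second case all DoFs of $v$ on $\partial\Omega$ vanish.

Let $\omega_S$ be the union of the simplices that meet $S$. By the trace, Poincar\'e and inverse inequalities, the DoFs of $v-w_S$ on the faces of $S$ are bounded by $Ch_S^{n/2}(|w|_{\rmH^1(\omega_S)}+\|f\|_{\rmL^2(S)})$. By \eqref{eq:stab} and scaling,
\[
h_S^{-1}\|v-w_S\|_{\rmL^2(S)}+|v|_{\rmH^1(S)}\le C\big(|w|_{\rmH^1(\omega_S)}+\|f\|_{\rmL^2(S)}\big).
\]
Summing the squares over $S$ gives the bound.
\end{proof}

\section{The Powell--Sabin complex in high dimension}\label{sec:ps}

\paragraph{Spaces and alignments.}
We recall the construction of \cite[\S\S6--7]{CH}. Each $T\in\calT$ has an \emph{inpoint} $W_T$ in its relative interior. For $1\le k\le n$, the subdivision $\calR_{k-1}(S)$ has as $n$-simplices the convex hulls
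\begin{equation}\label{eq:small}
[U_{k-1},W_{U_k},\dots,W_{U_n}],\qquad U_{k-1}\subset U_k\subset\dots\subset U_n=S,\quad\dim U_m=m .
\end{equation}
Let $K^k(S)$ be the space of closed continuous $k$-forms that are piecewise affine on $\calR_{k-1}(S)$. Put $K^0(S)=\R$ and $K^{n+1}(S)=0$. With $\poin_S$ and $\kappa_S$ centred at $W_S$, the spaces in question are
\[
A^k_{\mathrm{PS}}(S)=K^k(S)+\poin_SK^{k+1}(S).
\]
Restrictions are double traces. We use the following result of \cite[\S6]{CH}, valid for any inpoints.
\begin{itemize}
\item[(F4)] For $k\ge1$, an element of $K^k(S)$ is zero if it vanishes at the vertices of $S$ and has zero integrals on the $k$-faces of $S$.
\end{itemize}

Let $\W_T$ be the span of the vectors $W_U-W_T$, for all $U\in\calT$ containing $T$. We always have $\W_T+\vect T=\R^n$, and $\W_U\subseteq\W_T$ when $T\subseteq U$. We call the inpoints \emph{aligned} if this sum is direct for every $T$. For $n=3$ this is the Worsey--Piper condition. In general it is the condition suggested in a remark of \cite[\S7]{CH}.

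\paragraph{Continuous Whitney forms.}
Suppose that the inpoints are aligned, and let $\pi_U$ be the linear projection onto $\vect U$ along $\W_U$. Fix $k\ge1$. For a face $U$ of $S$ with $\dim U\ge k$, let $\mu_U$ be the hat function of $W_U$ on $\calR_{k-1}(S)$. For a Whitney form $\omega\in\rmP^-_1\Lambda^k$ define
\begin{equation}\label{eq:bub}
\bub\omega=(k+1)\sum_{\dim U\ge k}\mu_U\,\pi_U^\star\big(\omega(W_U)\big).
\end{equation}

\begin{lemma}\label{lem:bub}
The form $\bub\omega$ is continuous, is piecewise affine on $\calR_{k-1}(S)$ and vanishes at the vertices of $S$. It has the same integrals on $k$-faces as $\omega$, and $\rmd\bub\omega=\rmd\omega$. Its trace on a face $T$ depends only on $\pull_T\omega$, and not on $S$.
\end{lemma}

\begin{proof}
\pt{i} On a face $T$ only the terms with $U\subseteq T$ survive, and they depend only on $\pull_T\omega$. On a $k$-face $U$ the pullback of $\omega$ is constant, and $\mu_U$ has mean $1/(k+1)$. This proves everything except the formula for the differential.

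\pt{ii} Work on the simplex \eqref{eq:small}. Write $W_m$, $\pi_m$ and $\mu_m$ for the objects attached to $U_m$, and put $\omega_m=\omega(W_m)$. For $k\le m\le n$ put $e_m=W_m-W_{m-1}$ and $\tau_m=\sum_{l\ge m}\mu_l$. The affine function $\tau_m$ vanishes on $U_{m-1}$, and $\rmd\tau_m(e_l)=\delta_{ml}$.

By alignment, $\W_{U_m}$ is spanned by $e_{m+1},\dots,e_n$ for $k-1\le m\le n$. Hence $\pi_m=\pi_{m-1}+e_m\otimes\rmd\tau_m$. For every constant form $\theta$ this gives
\begin{equation}\label{eq:tel}
\pi_m^\star\theta-\pi_{m-1}^\star\theta=\rmd\tau_m\wedge\pi_{m-1}^\star(\theta\ctr e_m).
\end{equation}

\pt{iii} Let $\sigma$ be the constant form $\rmd\omega/(k+1)$. Since $\omega$ is a Whitney form, $\omega_m-\omega_{m-1}=\sigma\ctr e_m$. Since $\pi_{k-1}$ has rank $k-1$, the map $\pi_{k-1}^\star$ annihilates $\omega_{k-1}$ and $\sigma$. Summation by parts gives
\[
\frac{\bub\omega}{k+1}=\sum_{m=k}^n\tau_m\big(\pi_m^\star\omega_m-\pi_{m-1}^\star\omega_{m-1}\big).
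\]
By \eqref{eq:tel}, $\rmd\tau_m\wedge\pi_m^\star\omega_m=\rmd\tau_m\wedge\pi_{m-1}^\star\omega_m$. Using \eqref{eq:tel} once more,
\[
\frac{\rmd\bub\omega}{k+1}=\sum_{m=k}^n\rmd\tau_m\wedge\pi_{m-1}^\star(\sigma\ctr e_m)
=\sum_{m=k}^n(\pi_m^\star\sigma-\pi_{m-1}^\star\sigma)=\sigma .\qedhere
\]
\end{proof}

\paragraph{Compatibility.}

\begin{theorem}\label{thm:ps}
In any dimension $n\ge2$, the spaces $A^k_{\mathrm{PS}}(S)$ define a compatible FES on $\calT$ if and only if the inpoints are aligned. In that case the vertex values of $u$ and $\rmd u$, and for $k\ge1$ the integrals on $k$-faces, are unisolvent. In particular
\[
\dim A^0_{\mathrm{PS}}(S)=(n+1)^2,\qquad
\dim A^k_{\mathrm{PS}}(S)=(n+2)\binom{n+1}{k+1}\quad(k\ge1).
\]
\end{theorem}

\begin{proof}
In (i)--(iv) we suppose that the inpoints are aligned.

\pt{i} Put $L^0(S)=\rmP_1$, and $L^k(S)=\rmP_1\Lambda^k+\bub\rmP^-_1\Lambda^k$ for $k\ge1$. By Lemma \ref{lem:bub}, the vertex values and the integrals on $k$-faces are unisolvent on $L^k(S)$. The space of traces on a face $T$ does not depend on $S$, and a trace is determined by the DoFs on the faces of $T$.

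The elements of $L^k(S)$ have constant differential. So such an element is closed exactly when its integrals form a cocycle. By (F4), an element of $K^k(S)$ equals its interpolant in $L^k(S)$. Thus $K^k(S)$ is the space of closed elements of $L^k(S)$.

\pt{ii} All values of the DoFs are attained in $A^k_{\mathrm{PS}}(S)$. Let $c\in\calC^k(S)$ be the prescribed integrals, which for $k=0$ are the vertex values. By (i) there is $v\in K^{k+1}(S)$ with integrals $\delta c$ and with the vertex values prescribed for $\rmd u$. The cochain $c-\int\poin_Sv$ is a cocycle. By (i) again, we can add an element of $K^k(S)$ to $\poin_Sv$ to obtain the prescribed integrals and vertex values.

\pt{iii} Let $u\in A^k_{\mathrm{PS}}(S)$ and $u'\in A^k_{\mathrm{PS}}(S')$ have the same DoFs on the faces of a common face $T$. We allow $S=S'$. We show that they have the same double trace on $T$. By Stokes' theorem and (i), $v=\rmd u$ and $v'=\rmd u'$ have the same trace on $T$.

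The form $v-v(W_S)$ is homogeneous of degree one about $W_S$. So $\poin_Sv-\kappa_Sv/(k+2)$ is affine, and
\[
u-\frac{\kappa_Sv}{k+2}\in L^k(S),\qquad u'-\frac{\kappa_{S'}v'}{k+2}\in L^k(S').
\]
On $T$ we have $\kappa_Sv-\kappa_{S'}v'=v\ctr(W_{S'}-W_S)$. The vector $W_{S'}-W_S$ lies in $\W_U$ for every face $U$ of $T$. So contraction with it annihilates the terms of \eqref{eq:bub} that survive on $T$, and $v\ctr(W_{S'}-W_S)$ is affine on $T$. Hence the trace of $u-u'$ on $T$ is the trace of an element of $L^k(S)$. Its DoFs vanish, so it is zero.

\pt{iv} By (ii) and (iii), the space of double traces on $T$ does not depend on $S$, and is isomorphic to the space of values of the DoFs on the faces of $T$. Extension from $\partial T$ is then immediate. Under this isomorphism the complex on $T$ is the direct sum of $\calC^\bs(T)$ and of one complex for each vertex. The latter is $\mathrm{Alt}^1$ at index $0$ and $\mathrm{Alt}^k\oplus\mathrm{Alt}^{k+1}$ at index $k\ge1$, with differential $(u(V),\rmd u(V))\mapsto(\rmd u(V),0)$. It is exact. So the FES is compatible, and counting DoFs gives the dimensions.

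\pt{v} Conversely, suppose that the FES is compatible. Let $a$ be any continuous function that is affine on each simplex of $\calT$. By (F1) there is $\varphi\in A^0_{\mathrm{PS}}(\calT)$ with $\varphi=a$ and $\rmd\varphi=0$ at all vertices. For $T\subset U$, the form $\rmd\varphi$ is affine on the segment $[W_T,W_U]$, so
\begin{equation}\label{eq:trap}
\varphi(W_U)-\varphi(W_T)=\tfrac12\big(\rmd\varphi(W_U)+\rmd\varphi(W_T)\big)(W_U-W_T).
\end{equation}
Letting $T$ run through the vertices of $U$, we find that $\rmd\varphi(W_U)=2\,\rmd a$ on $\vect U$, and then that $\varphi(W_U)=a(W_U)$. This holds for all $U$. For general $T\subset U$, equation \eqref{eq:trap} now reduces to $\rmd\varphi(W_T)(W_U-W_T)=0$.

So $\rmd\varphi(W_T)$ annihilates $\W_T$, while its restriction $2\,\rmd a$ to $\vect T$ is arbitrary. Therefore $\W_T\cap\vect T=0$.
\end{proof}

\begin{remark}
Geometric constraints of this kind, for the scalar $\rmC^1$ quadratic interpolant in $\R^n$, go back to Sorokina and Worsey \cite{SW}. For $k=n-1$, the forms \eqref{eq:bub} are face bubbles with constant divergence. Such bubbles were obtained in \cite{CH} by counting dimensions, and in \cite{GN} on Alfeld splits.
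\end{remark}

\section*{Outlook}

Three questions are left open.
\begin{itemize}
\item Theorem \ref{thm:main} is optimal in degree and in the number of DoFs, but we have no useful bound on the number of simplices in $\calR$. Economical subdivisions would be needed for computations.
\item We do not know whether every mesh in dimension $n\ge3$ admits aligned inpoints. By Theorem \ref{thm:ps}, this is the only obstacle to using the Powell--Sabin complex.
\item Our constants depend on the type. Estimates that are uniform in the polynomial degree would require more information on the operators $H_T$.
\end{itemize}

\end{document}
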